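# The Euler equations as the limit of a deterministic system of hard spheres with bounded marginals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ hard spheres of diameter $\varepsilon$, without noise, when the collision rate $N\varepsilon^{d-1}$ diverges and the volume fraction $N\varepsilon^d$ vanishes. No relation is imposed between these two limits, so that $N$ may go to infinity first at fixed volume fraction. We prove local equilibrium, and convergence to smooth solutions of the compressible Euler equations, under one a priori assumption on the evolution: the five-particle marginal is bounded above by a Gaussian. No ergodicity is assumed. The proof replaces collision trees by an entropy comparison with a noisy dynamics, which rests on the convexity of the spheres.

## 1. Introduction

### 1.1. From particles to fluids

The large-scale behaviour of $N$ hard spheres of diameter $\varepsilon$ in the unit torus $\mathbf T^d$, $d\ge2$, depends on two numbers,
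$$\alpha=N\varepsilon^{d-1},\qquad \eta=N\varepsilon^d .$$
The first measures the number of collisions of a particle per unit time, and the second is the volume fraction. As $\alpha\to\infty$ the gas should be in local equilibrium and follow the Euler equations. This part of Hilbert's sixth problem has been approached in two ways, reviewed in [18].

The direct way, which goes back to Morrey [13], keeps $\eta$ fixed. It requires ergodic information on the deterministic dynamics that is not available. Olla, Varadhan and Yau [15] obtain this information by adding a weak noise, and Nachtergaele and Yau [14] assume it. Both works also need to control large velocities, by modifying the kinetic energy or by a further assumption.

The second way goes through the Boltzmann equation, using Lanford's limit [12] and then the fluid limit of Caflisch [5]. It was completed by Deng, Hani and Ma.

**Theorem 1.1** ([6, 7]). *Let $d\in\{2,3\}$. Suppose that the Boltzmann equation with collision rate $\alpha\geq1$ has a solution on $[0,T]$, $T\geq1$, which satisfies a fixed Gaussian bound, as does its initial spatial gradient. If $\alpha T\ll(\log|\log\varepsilon|)^{1/2}$, the correlation functions of the grand canonical gas with the corresponding chaotic data are asymptotic in $L^1$ to the tensor powers of this solution.*

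Hua [10] treats $d\geq4$, with a similar restriction on $\alpha$. At fixed volume fraction, by contrast, $\alpha$ is of order $1/\varepsilon$.

### 1.2. The role of a priori bounds

Bodineau, Gallagher and Saint-Raymond [2] derived Brownian motion for a tagged sphere in a gas at equilibrium. There the maximum principle bounds all the marginals by Gaussians for all times. Even with these bounds, their argument requires $\alpha\ll\sqrt{\log\log N}$, because the size of collision trees grows exponentially with time. The same growth limits the equilibrium theory of [3].

We show that a bound of this type, on a single marginal, is enough to reach the nonlinear fluid equations in the whole dilute range $1\ll\alpha\ll1/\varepsilon$. Of the two ingredients missing from the direct approach, ergodicity and a priori bounds, the first is thus removed for dilute gases. We do not remove the second.

## 2. Strategy and main results

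### 2.1. Dynamics with and without noise

For a noisy dynamics, the initial entropy bounds the total entropy production. Over many mean free times the production rate is therefore small, and this forces local equilibrium. A Hamiltonian flow produces no entropy, but we shall see that a noise can be attached to it at negligible cost.

Perturb a trajectory by independent kicks, much smaller than the diameter. If the initial state is held fixed, the perturbation grows explosively. If instead the initial velocities and the final positions are held fixed, convexity keeps it small, uniformly in $N$. The perturbed path has the same collisions as the true one. Its law is within relative entropy $O(N)$ of a Markov chain, with a constant that does not depend on the length of the time interval. Each collision magnifies the kicks enough to make the next partner a random choice. This holds in both directions of time, and comparing the two directions gives Maxwellian velocities.

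Several ideas are borrowed. The monotonicity of $\delta x\cdot\delta v$ is the classical tool for semi-dispersing billiards [19]. That a trajectory is determined by its itinerary and boundary data is a convexity property in the spirit of [4]. Comparing noisy and true orbits by shadowing is classical for a fixed hyperbolic system [11, 16]. We also use velocity averaging [9], Yau's relative entropy method [20], and the velocity cutoff of [14]. To our knowledge, the comparison uniform in $N$ (Proposition 4.1) and its use to prove local equilibrium are new.

### 2.2. The gas of hard spheres

The particles $z_i=(x_i,v_i)$ move freely in $\mathbf T^d$ and collide elastically at distance $\varepsilon$. Outside a null set, trajectories have locally finitely many collisions, which are binary, non-grazing and not simultaneous, and the flow preserves Lebesgue measure [1].

Let $f_N(t)$ be the evolution of a symmetric probability density $f_N^0$, and let $f_N^{(k)}$ be its marginals. Write $H(\cdot\,|\,\cdot)$ for relative entropy, and
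$$M_{\rho,u,\Theta}(v)=\rho\,(2\pi\Theta)^{-d/2}e^{-|v-u|^2/2\Theta},\qquad M=M_{1,0,1}.$$
Fix $T>0$. We consider any sequence of systems such that
$$\alpha\to\infty,\qquad\eta\to0. \tag{2.1}$$
Our assumption on the evolution is that, for constants $C_0,b>0$ independent of $N$,
$$\frac1T\int_0^Tf_N^{(5)}(t,z_1,\dots,z_5)\,dt\le C_0\exp\Big(-b\sum_{i=1}^5|v_i|^2\Big)\quad\text{a.e.}\tag{B}$$

### 2.3. Main results

A cube of side $1/\alpha$ contains on average $\mu=N/\alpha^d=\eta^{1-d}$ particles. Define the local velocity distribution
$$\pi_{t,x}=\mu^{-1}\sum_i\mathbf 1_{\{x_i(t)\in x+[0,1/\alpha)^d\}}\,\delta_{v_i(t)} .$$
Let $\mathfrak M$ be the set of Maxwellians, including zero, and let $\operatorname{dist}$ be the bounded Lipschitz distance.

**Theorem 2.1** (Local equilibrium). *Assume (2.1), (B) and $H(f_N^0|M^{\otimes N})\le C_0N$. Then*
$$\int_0^T\!\!\int_{\mathbf T^d}\mathbb E\,\operatorname{dist}(\pi_{t,x},\mathfrak M)\,dx\,dt\longrightarrow0 .$$

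The initial data need not be chaotic, and the statement remains valid after shocks have formed.

Next, let $(\rho,u,\Theta)$ be a $C^2$ solution on $[0,T]\times\mathbf T^d$, with $\rho,\Theta>0$ and $\int\rho=1$, of
$$\begin{aligned}&\partial_t\rho+\nabla\cdot(\rho u)=0,\qquad \partial_t(\rho u)+\nabla\cdot(\rho u\otimes u)+\nabla(\rho\Theta)=0,\\&\partial_t\Theta+u\cdot\nabla\Theta+\tfrac2d\,\Theta\,\nabla\cdot u=0 .\end{aligned}\tag{2.2}$$
Set $M_t(x,v)=M_{(\rho,u,\Theta)(t,x)}(v)$ and $e_N(t)=N^{-1}H(f_N(t)|M_t^{\otimes N})$.

**Theorem 2.2** (Euler equations). *Assume (2.1), (B) and $e_N(0)\to0$. Then $\sup_{t\le T}e_N(t)\to0$. In particular, for each $k$, $f_N^{(k)}(t)-M_t^{\otimes k}\to0$ in $L^1$, uniformly on $[0,T]$.*

Take for $f_N^0$ the local Gibbs state, that is, $M_0^{\otimes N}$ conditioned on the absence of overlaps. Inserting the particles one at a time shows that $e_N(0)\le C\eta$. A diagonal argument then gives the following statement in the hydrodynamic scaling.

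**Corollary 2.3.** *If the local Gibbs states satisfy (B) with constants independent of $N$ and of $\eta$ small, then*
$$\lim_{\eta\to0}\ \limsup_{N\to\infty,\ N\varepsilon^d=\eta}\ \sup_{t\le T}e_N(t)=0 .$$

### 2.4. Scope of the results

Condition (B) is assumed, not proved. It is only an upper bound, with arbitrary constants, and it asserts neither independence nor a lower bound on the collision rate. It holds for all times when $f_N^0$ is bounded by a constant times a Gibbs measure [2]. We do not know how to prove it for a nonconstant solution of (2.2).

Our results therefore do not contain Theorem 1.1, which needs no such assumption in its range. They show that, for a dilute gas, blow-up of the five-particle marginal is the only possible obstruction to the Euler limit. We obtain no rate, and no correction to the ideal gas law at fixed $\eta$.

### 2.5. Structure of the paper

Section 3 gives the a priori estimates and the formal argument. Section 4 compares the flow with a noisy dynamics. Theorem 2.1 is proved in Section 5 and Theorem 2.2 in Section 6. The convexity lemmas are in Appendix A, and Appendix B excludes collisionless limits.

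## 3. The local limit and formal derivation of equilibrium

### 3.1. Kinetic variables

Until Section 6 we multiply lengths and times by $\alpha$. The torus then has side $\alpha$, the diameter is $\eta$, the density is $\mu$, and $\mu\eta^{d-1}=1$. We take $\alpha$ to be an integer; otherwise unit cubes are replaced by cubes of side $\alpha/\lfloor\alpha\rfloor$.

We choose the origin of space-time at random, uniformly in the torus and in $[\sqrt\alpha,\alpha T-\sqrt\alpha]$, and include this choice in $\mathbb E$. By (B), on bounded time intervals,
$$\text{the density of ordered $k$-tuples of particles is at most }\ C\mu^ke^{-b\sum|v_i|^2},\qquad k\le5.\tag{3.1}$$
By conservation and convexity of the entropy, the law at time $0$ has entropy at most $C_0N$ relative to $M^{\otimes N}$ with uniform positions. Both properties are invariant under time reversal.

A collision of an ordered pair $(i,j)$ has *datum* $\zeta=(t,x,V)$ with $V=(v,v_*,\nu)$. Here $x=x_i$, the velocities $v,v_*$ are incoming, and $\nu=(x_j-x_i)/\eta$. With $v',v_*'$ the outgoing velocities, the measure
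$$dm(V)=((v-v_*)\cdot\nu)_+\,dv\,dv_*\,d\nu$$
is invariant under the involutions $V\mapsto V'=(v',v_*',-\nu)$ and $V\mapsto(v_*,v,-\nu)$. A *flight* is the motion of a particle between two consecutive collisions.

**Lemma 3.1.** *Let $J$ be a bounded interval.*

(i) *Let $2\le k\le5$ and $\varphi\ge0$. Sum $\varphi(t,z_1,\dots,z_k)$ over the collisions in $J$, with $z_1,z_2$ the incoming states, and over all choices of $k-2$ other particles. The expectation of this sum is at most*
$$C\mu^{k-1}\int_J\!dt\int\varphi\,e^{-b\sum|v_i|^2}\,dx_1\,dm\,dz_3\cdots dz_k .$$
*The analogous bound holds for outgoing states.*

(ii) *For $\ell\le1$, the expected number of flights of duration at most $\ell$ that end in $J$ is at most $CN(|J|+\ell)\ell$.*

*Proof.* For small $\delta$, no other collision occurs during the time $\delta$ preceding a given one. The sum in (i) is thus at most the $\liminf$ of $\delta^{-1}\int dt\sum\varphi$, where the sum runs over the $k$-tuples whose first two particles would touch within time $\delta$, and $\varphi$ is evaluated at that contact. Fatou's lemma and (3.1) give (i).

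For (ii), consider the shorter of the two flights ending at a collision. It starts when some $i$ collides with $j$ and ends when $i$ meets $r$, and both $i$ and $r$ move freely meanwhile. If $r\ne j$, apply (i) with $k=3$ at its start. If $r=j$, the pair goes around the torus, so its relative speed exceeds $1/\ell$, and we apply (i) with $k=2$. ∎

### 3.2. Regular collisions

Fix a large constant $A=A(d)$. Choose $h$ with $1/h$ an integer and $h\sim\eta^{1/A^2}$, and set
$$\theta=h^A,\qquad\sigma=\eta\theta,\qquad\sigma_*=\sigma h^{-3},\qquad t_n=nh .$$
We write $X\preceq Y$ if $X\le Ch^{-C}Y$ with an exponent independent of $A$. Such losses are absorbed by any factor $\theta$.

Step $n$ is the interval $[t_n,t_{n+1}]$. Let $c_{i,n}$ be the number of collisions of particle $i$ in this step. Let $\mathcal C_n$ be the set of ordered pairs that would collide in it if the other particles were absent.

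Call a particle *admissible* in step $n$ if:

- its speed at $t_n$ is at most $1/h$, it has no collision within time $h^2$ of $t_n$ or $t_{n+1}$, and $c_{i,n}\le1$;
- when $c_{i,n}=1$, its partner also has these properties and the collision satisfies $(v-v_*)\cdot\nu\ge h$.

An admissible particle is *isolated* if, during the step, its free path from $t_n$ stays at distance more than $\eta+20\sigma_*$ from the free path of every admissible particle other than its partner. It is *regular* if it and its partner, if any, are isolated.

**Lemma 3.2.** *In each step,*
$$\mathbb E\sum_{i\text{ not regular}}(1+c_{i,n})\le CNh^2,\qquad\mathbb E\sum_ic_{i,n}^{3/2}\le CN .$$
*The expected number of pairs in $\mathcal C_n$ that are not collisions between regular particles is at most $CNh^{3/2}$.*

*Proof.* If $c_{i,n}\geq2$, the step contains $c_{i,n}-1$ flights of $i$, of durations $\ell_e$. By convexity, $(c_{i,n}-1)^{3/2}\le\sum_e(h/\ell_e)^{1/2}$. Lemma 3.1(ii) bounds the expected total by $CNh^2$. The other failures of admissibility contribute $CNh^2$ by Lemma 3.1(i) and (3.1).

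Suppose two admissible particles that are not partners violate isolation. Either their minimal free distance lies in $(\eta,\eta+20\sigma_*]$, or one of them belongs to two distinct unordered pairs of $\mathcal C_n$. By (3.1) these events contribute $CN\sigma_*/\eta$ and $CNh^2$.

Finally, if $\deg i$ is the number of pairs of $\mathcal C_n$ containing $i$, then $\mathbb E\sum_i(\deg i)^2\le CNh$. The last claim follows by Cauchy–Schwarz. ∎

### 3.3. The local limit

Set $F_t=\mu^{-1}\sum_i\delta_{z_i(t)}$ and $Q=\mu^{-1}\sum\delta_\zeta$, the sum being over ordered collisions.

**Lemma 3.3.** *Along a subsequence, $(F_t\,dt,Q)$ converges vaguely in law to a pair $(f\,dt\,dx\,dv,\ q\,dt\,dx\,dm)$ that is stationary in space and time. Moreover $\mathbb Ef^2\le Ce^{-2b|v|^2}$, $\mathbb Eq^2\le Ce^{-2b(|v|^2+|v_*|^2)}$, and*
$$(\partial_t+v\cdot\nabla_x)f=\int\big(q(V')-q(V)\big)((v-v_*)\cdot\nu)_+\,dv_*\,d\nu .\tag{3.2}$$

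*Proof.* The first moments give tightness, and the random origin gives stationarity. By Lemma 3.2, $Q$ has the same limit as the measure built from the pairs of the sets $\mathcal C_n$.

For $\varphi\ge0$, apply (3.1) with $k\le4$ in each step, and Minkowski's inequality in time. The limit of $\langle Q,\varphi\rangle$ has $L^2$ norm at most $C\int\varphi e^{-b(|v|^2+|v_*|^2)}\,dt\,dx\,dm$. The diagonal terms contribute only $O((\mu h)^{-1/2})$. This yields the density $q$ and its bound, and $f$ is treated in the same way. Equation (3.2) is the limit of the exact balance for $F_t$ tested against a smooth function. ∎

By Skorokhod's theorem we may assume that the convergence is almost sure. The time variation of $\langle F_t,\varphi\rangle$ is controlled by $F_t\,dt$ and $Q$, whose limits have no atoms in time. So $F_t$ also converges locally uniformly in $t$.

### 3.4. The formal argument

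Consider a short flight with velocity $v$. It ends with a collision $V=(v,v_*,\nu)$. It begins with a collision $W'$, where $W=(v,u,\nu_0)$ and $u$ is the other outgoing velocity. The natural measure on these parameters is
$$d\Lambda=((v-u)\cdot\nu_0)_+((v-v_*)\cdot\nu)_+\,dv\,du\,dv_*\,d\nu_0\,d\nu .$$
If outgoing directions are slightly random, such flights occur with density $q(W')f(v_*)$. By time reversal they also occur with density $q(V)f(u)$. Hence we expect that
$$q(W')\,f(v_*)=q(V)\,f(u)\qquad\text{for a.e. $(t,x)$ and $\Lambda$-a.e. $(W,V)$.}\tag{3.3}$$
We shall prove (3.3), and then deduce from it that $f$ is a Maxwellian.

## 4. Comparison with a noisy dynamics

Throughout this section $K$ is a fixed integer, and $n_K=K/h$.

### 4.1. The noisy chain

Let $Z$ be a configuration, possibly with overlaps, and let $D$ be a set of *marked* particles. Two unmarked particles are *matched* if:

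- they are initially disjoint, and their free paths come into contact within time $h$;
- neither free path comes within distance $\eta$ of the free path of another unmarked particle during that time.

Let $\Phi^\circ(Z,D)$ be the configuration at time $h$ when matched pairs follow the two-body dynamics and all other particles move freely.

On $\mathbf R^{2d}$ let $p(w)=c\,\sigma^{-2d}(1+|w|/\sigma)^{-10d}$ be a probability density. It satisfies
$$\log\frac{p(w)}{p(w')}\le10d\,\log\Big(1+\frac{\min(|w'-w|,|w'|)}\sigma\Big).\tag{4.1}$$

Define the law $\mathsf R$ of a path $(\tilde Z_n,D_n)$ as follows. The state $\tilde Z_0$ has independent particles, with uniform positions and velocities of law $M$. In each step every particle is marked independently with probability $h^2$. We set $\hat Z_{n+1}=\Phi^\circ(\tilde Z_n,D_n)$, and $\tilde Z_{n+1}$ is obtained from $\hat Z_{n+1}$ by adding to each particle an independent noise of density $p$.

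All paths are lifted to $\mathbf R^d$ so that their final positions lie in $[0,\alpha)^d$. We write $Z_n=(z_{i,n})_i$ for the true state at $t_n$.

**Proposition 4.1.** *There is a random path $(\tilde Z_n,D_n)_{n\le n_K}$, defined jointly with the true trajectory, with the following properties.*

(a) *Its law $\mathsf P$ satisfies $H(\mathsf P|\mathsf R)\le C_0N+o(N)$.*

(b) *$\mathbb E|D_n|\le CNh^2$. A particle outside $D_n$ is regular in step $n$, and its partner, if any, is outside $D_n$.*

(c) *For $i\notin D_n$, we have $|\tilde z_{i,n}-z_{i,n}|\le\sigma_*$ and $|\hat z_{i,n+1}-z_{i,n+1}|\le3\sigma_*$. A colliding pair outside $D_n$ also collides when started from $\tilde Z_n$, with a datum satisfying $|\tilde\zeta-\zeta|\preceq\sigma$.*

*Proof.* **Step 1. The displacement.** Let $a_{i,n}$ be the time elapsed at $t_n$ since the last collision of $i$, and set $\kappa_{i,n}=\min(1,\sqrt{a_{i,n}}/h)$. Lemma 3.1 gives $\mathbb P(a_{i,n}<a)\le Ca$. Hence
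$$\mathbb E\log(1/\kappa_{i,n})\le Ch^2,\qquad\mathbb E\,\kappa_{i,n}^{-1}\le C .$$
Take independent variables $\hat w_{i,n}$ of density $p$, and put $w_{i,n}=(\kappa_{i,n}\hat w^x_{i,n},\hat w^v_{i,n})$. With $\Phi_h$ the true flow, solve the linear problem for $\xi_n=(\delta x_n,\delta v_n)$:
$$\xi_n=D\Phi_h(Z_{n-1})\,\xi_{n-1}+w_n\quad(1\le n\le n_K),\qquad\delta v_0=0,\quad\delta x_{n_K}=0 .\tag{4.2}$$
Set $\tilde Z_n=Z_n+\xi_n$.

By Lemma A.1, each coordinate of $\delta x_{i,n}$ and of $\kappa_{i,n}\delta v_{i,n}$ is a linear form in $\hat w$ of Euclidean norm at most $Ch^{-2}$. Conditionally on the true trajectory, the Marcinkiewicz–Zygmund inequality therefore gives
$$\|\delta x_{i,n}\|_{L^{2d+2}}+\|\kappa_{i,n}\delta v_{i,n}\|_{L^{2d+2}}\le C\sigma h^{-2}.\tag{4.3}$$

**Step 2. The marks.** Let $D_n$ consist of the non-regular particles, the regular ones for which one of $|\xi_{i,n}|$, $|\xi_{i,n+1}|$, $|w_{i,n+1}|$ exceeds $\sigma_*$, and the partners of the latter. Regular particles have $\kappa_{i,n}=\kappa_{i,n+1}=1$. So (b) follows from Lemma 3.2, (4.3) and Chebyshev's inequality.

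By the margins in the definition of regularity, the matched pairs of $(\tilde Z_n,D_n)$ are exactly the true colliding pairs outside $D_n$. We claim that, for $i\notin D_n$,
$$\tilde z_{i,n+1}-\hat z_{i,n+1}=w_{i,n+1}+O_\preceq(\sigma\theta).\tag{4.4}$$

For a free particle there is no error. For a colliding pair, write its states at $t_n$ and $t_{n+1}$ as functions $\mathsf A(\zeta)$ and $\mathsf B(\zeta)$ of the datum. Their first and second derivatives are $\preceq1$, and $\mathsf A^{-1}$ has local Lipschitz constant $\preceq1/\eta$.

Define $\delta\zeta$ by $D\mathsf A\,\delta\zeta=\xi_n$, so that $D\mathsf B\,\delta\zeta=\xi_{n+1}-w_{n+1}$. Both vectors are $O(\sigma_*)$ on the pair. The tangential part of the variation of $v-v'=((v-v_*)\cdot\nu)\nu$ gives $|\delta\nu|\le C\sigma_*/h$. The normal part of the variation of the relative position gives $|\delta t|\le C\sigma_*/h$. Hence $|\delta\zeta|\preceq\sigma$.

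It follows that $\mathsf A(\zeta+\delta\zeta)=\mathsf A(\zeta)+\xi_n+O_\preceq(\sigma^2)$, and therefore $\tilde\zeta=\zeta+\delta\zeta+O_\preceq(\sigma^2/\eta)$. Applying $\mathsf B$ proves (4.4) and (c).

**Step 3. The density of the perturbed path.** Let $\Gamma$ be the true itinerary. For each particle and step, it is the ordered list of partners, each with the lattice vector specifying its periodic image.

On the set of initial data with itinerary $\Gamma$, the map from $Z_0$ to the initial velocities $V_0$ and the final positions $X_K$ is injective, by Lemma A.2. Its Jacobian $J=|\det\partial X_K/\partial X_0|$ is nonzero, by Lemma A.1. By the boundary conditions in (4.2), the perturbed path has the same $V_0$ and $X_K$ as the true one.

For fixed $(\Gamma,V_0,X_K)$, the remaining coordinates of the perturbed path are an affine function of $w$, with Jacobian $1/J$. Indeed, the map $(\delta x_0,\xi_1,\dots,\xi_{n_K})\mapsto(\delta x_0,w)$ is triangular with determinant one. Replacing the coordinate $\delta x_0$ by $\delta x_{n_K}$ then multiplies the determinant by $\pm J$.

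By Fubini's theorem, $(Z_0,w)\mapsto(\Gamma,\tilde Z)$ is thus injective and preserves Lebesgue measure. The marks are functions of $(Z_0,w)$. If $f^0$ is the density of $Z_0$, the density of $(\Gamma,\tilde Z,D)$ is
$$f^0(Z_0)\prod_{i,n}\kappa_{i,n}^{-d}\,p(\hat w_{i,n}).\tag{4.5}$$

**Step 4. The entropy.** Extend $\mathsf R$ by drawing $\Gamma$ conditionally on $(\tilde Z,D)$. In step $n$, an unmarked particle receives the list given by the matching. A marked particle $i$ receives a list of length $c$ with probability $2^{-c-1}$. Its entries $(j,a)$, with $a\in\alpha\mathbf Z^d$, are drawn independently with probabilities proportional to
$$\omega_{ija}=(1+|\tilde x_{i,n}-\tilde x_{j,n}-a|)^{-d-1}.$$
It suffices to bound the relative entropy of the extended laws. Since $\tilde Z_0$ and $Z_0$ have the same velocities, (4.5) shows that this entropy is at most $C_0N$ plus the following four contributions per step.

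*The factors $\kappa$.* They contribute at most $CNh^2$.

*The marks.* By (b), they contribute at most $CNh^2\log(1/h)$.

*The noise.* By (4.1) and (4.4), an unmarked particle contributes $\preceq\theta$, which is $O(h^2)$. For a marked particle we use (4.1) and the elementary inequality
$$\log X\le k\log(1/\eta)+\eta^kX,\tag{4.6}$$
with $k$ a large constant and $X=1+|\tilde z_{i,n+1}-\hat z_{i,n+1}|/\sigma$. The increment is bounded in terms of the velocities at $t_n$ and $t_{n+1}$, the distance $\ell_{i,n}$ travelled in the step, and $|\xi_{i,n}|+|\xi_{i,n+1}|$. So $\mathbb EX\le C/\sigma$, and the marked particles contribute at most $CNh^2\log(1/\eta)$.

*The lists.* By Lemma 3.2 and (b), the expected number of marked particles and of their entries is $O(Nh^2)$. An entry $(j,a)$ costs
$$(d+1)\log(1+|\tilde x_{i,n}-\tilde x_{j,n}-a|)+\log\sum_{j',a'}\omega_{ij'a'} .$$
The distance in the first term is at most $\eta+\ell_{i,n}+\ell_{j,n}+|\delta x_{i,n}|+|\delta x_{j,n}|$. Its sum over all collisions of the step has expectation $O(N)$. This follows from (4.3) and Hölder's inequality, since $c_{i,n}$ is bounded in $L^{3/2}$ and $\ell_{i,n}$ in $L^3$.

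For the second term, observe that
$$\omega_{ija}\le(1+|x_{i,n}-x_{j,n}-a|)^{-d-1}(1+|\delta x_{i,n}|)^{d+1}(1+|\delta x_{j,n}|)^{d+1}.$$
The true spheres do not overlap, so by (4.3) the conditional expectation of $\sum_{j,a}\omega_{ija}$ is at most $C\eta^{-d}$. Applying (4.6) to both terms, the lists contribute at most $CNh^2\log(1/\eta)$.

There are $K/h$ steps, so the total is $O(Nh\log(1/\eta))=o(N)$. ∎

### 4.2. Randomness of the collision parameters

Let $\mathcal O$ be the set of $(W,V)$ with $(v-u)\cdot\nu_0>0$ and $(v-v_*)\cdot\nu>0$, such that $v-u$ and $v-v_*$ are neither parallel nor orthogonal. Its complement is $\Lambda$-null. Fix $\tau\in(0,1)$ and test functions
$$\chi\in C_c^\infty(\mathbf R^{1+d}),\qquad\Psi\in C_c^\infty(\mathcal O),\qquad\psi\in C_c^\infty((0,1)),\quad{\textstyle\int}\psi=1 .$$

Let $\zeta=(t,x,W')$ be a datum in step $n$, and let $z$ be a state at time $t_n$. Follow the particle that leaves $x$ at time $t$ with velocity $v$. If it meets the free path of $z$ at time $t+s$, in a collision with parameters $V$, put
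$$Y(\zeta,z)=\psi(s/\tau)\Psi(W,V).$$
Otherwise put $Y=0$. Then $\int|Y|\,dz\le C\tau/\mu$. Since the support of $\Psi$ excludes grazing collisions, $Y$ is smooth. A change of size $r\ll\eta$ in its arguments changes it by at most $C(r/\eta)Y^\sharp$, where $Y^\sharp\geq0$ is defined like $Y$ with larger test functions.

Let $\langle\cdot\rangle$ denote averaging of the normal vector of $\zeta$ by a smooth symmetric Markov kernel of range $\theta^2$ on the sphere, the rest of the datum being fixed. Define
$$S=\frac1\mu\sum_n\sum_{(i,j)\in\mathcal C_n}\chi(t,x)\,g_{ij}(\zeta_{ij}),\qquad g_{ij}(\zeta)=\sum_{r\ne i,j}Y(\zeta,z_{r,n}),$$
and let $\bar S$ be the same sum with $\langle g_{ij}\rangle$ in place of $g_{ij}$.

**Proposition 4.2.** $\mathbb E|S-\bar S|\to0$.

*Proof.* By (3.1) with $k\le4$, we have $\mathbb E\sum|\chi|\,(g_{ij}^2+\langle g_{ij}^2\rangle)\le C\mu$. Truncating $g_{ij}$ at height $L$, before averaging, therefore changes $S-\bar S$ by $O(1/L)$ in $L^1$. Let $\Delta$ be the truncated difference.

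Let $\Delta_y$ be its translates by $y\in\mathbf Z\times(\mathbf Z/\alpha\mathbf Z)^d$. We keep the set $\mathcal J$ of those $y$ for which the time support of the translated $\chi$ lies in $(1,K-1)$. For large $K$, $|\mathcal J|$ is comparable to $K\alpha^d$. The origin is uniform, so after enlarging its time interval by $K$ it suffices to bound the average of $\mathbb E|\Delta_y|$ over $\mathcal J$.

*The noisy observable.* Put $E_n=D_{n-1}\cup D_n$. Define $\tilde\Delta_y$ like $\Delta_y$, with three changes:

- the pairs are those matched in $(\hat Z_n,E_n)$;
- their data are computed from $\tilde Z_n$, the term being zero if they do not collide in the step;
- the index $r$ runs outside $E_n$, and $z_{r,n}$ is replaced by $\hat z_{r,n}$.

Under $\mathsf R$, condition on the past, on $\hat Z_n$ and on $E_n$. The terms attached to distinct unordered pairs are then independent and bounded by $CL$. The datum of a pair has density
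$$\eta^{d-1}((v-v_*)\cdot\nu)_+\,(p\otimes p)\big(\mathsf A(\zeta)-(\hat z_{i,n},\hat z_{j,n})\big).$$
Moving $\nu$ by $\theta^2$ moves $\mathsf A(\zeta)$ by $\eta\theta^2=\sigma\theta$. On the support of the observable, it therefore changes this density by a factor $1+O(\theta)$. As the averaging kernel is symmetric, each term has conditional mean $O(L\theta)$.

Let $\mathcal N$ be the total number of matched pairs. For any signs $\varsigma_y$ and any $\lambda>0$, Hoeffding's lemma, applied step by step, gives
$$\mathbb E_{\mathsf R}\exp\Big(\lambda\mu\sum_y\varsigma_y\tilde\Delta_y-C_L(\lambda^2+\lambda\theta)\mathcal N\Big)\le1 ,$$
with $C_L$ independent of $K$. Sum over the $2^{|\mathcal J|}$ choices of signs, and apply the entropy inequality with Proposition 4.1(a).

Under $\mathsf P$, property (c) shows that the matched pairs are the true colliding pairs outside $E_n$. So $\mathbb E\mathcal N\le CNK$, and we obtain
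$$\lambda\mu\sum_y\mathbb E|\tilde\Delta_y|\le C_0N+o(N)+C_L\lambda^2NK .$$
With $\lambda=K^{-1/2}$, the average of $\mathbb E|\tilde\Delta_y|$ is at most $C_LK^{-1/2}+o(1)$.

*Return to the true trajectory.* We bound the expected contribution of one step to $\mu\sum_y|\Delta_y-\tilde\Delta_y|$.

- The omitted pairs contribute $O(LNh^{3/2})$, by Lemma 3.2 and (b).
- The omitted particles $r\in E_n$ contribute at most $C\sum_{r\in E_n}U_r$, where $U_r=\sum_{\mathcal C_n}(|Y|+\langle|Y|\rangle)(\zeta_{ij},z_{r,n})$. By (3.1) with $k\le5$, $\mathbb E\sum_rU_r^2\le CNh$. Cauchy–Schwarz and (b) give $O(Nh^{3/2})$.
- In the remaining terms, the datum and the state of $r$ are displaced by $\preceq\sigma$. By the bound involving $Y^\sharp$, they contribute $\preceq\theta Nh$.

The sum over the steps is $o(N)$. Hence $\limsup\mathbb E|S-\bar S|\le C/L+C_LK^{-1/2}$. Let $K\to\infty$, and then $L\to\infty$. ∎

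## 5. Proof of local equilibrium

### 5.1. The mean field limit of the averaged count

Define
$$\begin{aligned}I^+&=\int\chi\,\psi(s/\tau)\,\Psi\ q(t,x,W')\,f\big(t,x+s(v-v_*),v_*\big)\,ds\,d\Lambda\,dt\,dx,\\ I^-&=\int\chi\,\psi(s/\tau)\,\Psi\ q(t,x,V)\,f\big(t,x-s(v-u),u\big)\,ds\,d\Lambda\,dt\,dx .\end{aligned}$$

**Lemma 5.1.** *For fixed $\tau$, $\bar S\to I^+$ in $L^1$.*

*Proof.* Let $P_n=\mu^{-1}\sum_{\mathcal C_n}\delta_{\zeta_{ij}}$ and $\mathcal K(\zeta,z)=\mu\langle Y\rangle(\zeta,z)$. Up to the negligible terms $r\in\{i,j\}$,
$$\bar S=\sum_n\iint\chi\,\mathcal K\,dP_n\,dF_{t_n}.$$
All the variables range over bounded sets.

As the normal of $\zeta$ varies, $v$ moves on the sphere with diameter $[u,v]$. On the support of $\Psi$, the vector $v-v_*$ is not tangent to this sphere. The impact parameter of the second collision is therefore a smooth local coordinate for the normal of the first. Integrating in this coordinate, over a disc of radius $\eta$, produces a factor $1/\mu$. It shows that $\mathcal K$ is Lipschitz in $(\zeta,z)$ with constant $O(\theta^{-2d})$.

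We may thus mollify $P_n$ and $F_{t_n}$ in all variables at scale $\vartheta=\theta^{4d}$, with a total error $O(\theta^{2d})$ in $L^1$. For $A$ large, $\mu h\vartheta^{4d}\geq1$. So (3.1) gives, on bounded sets,
$$\mathbb E\|P_n^\vartheta\|_{L^2}^2\le Ch,\qquad\mathbb E\|F_{t_n}^\vartheta\|_{L^2}^2\le C .\tag{5.1}$$

Introduce the operator
$$\mathcal TF(x,W)=\int\psi(s/\tau)\,\Psi\,F\big(x+s(v-v_*),v_*\big)\,((v-v_*)\cdot\nu)_+\,ds\,dv_*\,d\nu .$$
Parametrize $z$ by its collision $(s,v_*,\nu)$. Then $\int\mathcal KF^\vartheta_{t_n}\,dz=\langle\mathcal TF\rangle$, where $F$ is $F_{t_n}^\vartheta$ transported freely up to time $t$. The error is $O(\eta\vartheta^{-C})$ times the local mass.

In the Fourier variable $k$ dual to $x$, the integral over $s$ is bounded by $C_\tau(1+|k\cdot(v-v_*)|)^{-1}$. The $L^2(dv_*)$ norm of this function on bounded sets is at most $C_\tau(1+|k|)^{-1/2}$. If $F_\delta$ denotes a mollification of $F$ in $x$ at a fixed scale $\delta$, it follows that
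$$\|\mathcal T(F-F_\delta)\|_{L^2}\le C_\tau\delta^{1/2}\|F\|_{L^2}.$$
By (5.1), replacing $F$ by $F_\delta$ costs $C_\tau h\delta^{1/2}$ per step, hence $C_\tau\delta^{1/2}$ in total.

After this replacement, the integrand is Lipschitz, with a constant bounded by $C_{\tau,\delta}$ times the local mass. We can remove the mollifications at scale $\vartheta$, the average $\langle\cdot\rangle$, and the transport over a time at most $h$. By Section 3.3, the result converges to $I^+$ with $f$ replaced by $f_\delta$. The convergence holds in $L^1$, because (3.1) and Hölder's inequality bound these variables in $L^{4/3}$. Finally let $\delta\to0$, using the $L^2$ bounds of Lemma 3.3. ∎

### 5.2. Counting short flights from both ends

**Proposition 5.2.** *Identity (3.3) holds almost surely.*

*Proof.* By Proposition 4.2 and Lemma 5.1, $S\to I^+$ in $L^1$. Let $S^-$ be the analogous sum for the reversed dynamics. It uses the same weight $\psi(s/\tau)\Psi(W,V)$, with $\chi$ evaluated at the later collision. Then $S^-\to I^-$.

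Each term of $S$ or $S^-$ prescribes a motion of three particles with two collisions. Consider this motion from the grid time preceding the first collision to the grid time following the second. Call the term *realized* if the true trajectory follows it.

Realized terms of $S$ and of $S^-$ describe the same flights. Their weights differ only through the argument of $\chi$, which moves by $O(\tau)$. Their expected total weight is $O(\tau)$, so the two realized sums differ by $O(\tau^2)$.

For small $\eta$, a prescribed motion has no further contact among its three particles. Indeed, on the support of the test functions, $s$ is bounded below and $u,v,v_*$ are not collinear. So if a term of $S$ is not realized, the first deviation is a collision with a fourth particle, and we apply Lemma 3.1(i) with $k=4$ at that collision.

The prescribed motion preserves Lebesgue measure. Given the time of the deviation, both the time of the first collision and the duration $s$ range over intervals of length $O(\tau+h)$. The unrealized terms therefore have expected weight $O(\tau^2)+o(1)$. The same holds for $S^-$.

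Thus $\mathbb E|I^+-I^-|\le C\tau^2$, with $C$ independent of $\tau$. Divide by $\tau$ and let $\tau\to0$. Continuity of translations in $L^2$ gives
$$\int\chi\,\Psi\,\big(q(W')f(v_*)-q(V)f(u)\big)\,d\Lambda\,dt\,dx=0\qquad\text{almost surely.}$$
A countable dense family of test functions concludes the proof. ∎

### 5.3. Proof of Theorem 2.1

Fix $(t,x)$ at which (3.3) holds and $\int f\,dv>0$. Choosing $u$ with $f(u)>0$ in (3.3) shows that $q(V)=a(v)f(v_*)$ for some function $a$. Substituting back gives $q(W')=a(v)f(u)=q(W)$. Since $q$ is symmetric under exchange of the two particles, $a=\lambda f$ for some $\lambda\ge0$. Therefore
$$q(V)=\lambda f(v)f(v_*)=\lambda f(v')f(v_*')=q(V').\tag{5.2}$$

The right-hand side of (3.2) thus vanishes where $\int f\,dv>0$. It also vanishes almost everywhere on $\{f=0\}$, because $f$ is absolutely continuous along almost every characteristic. So $f$ solves the free transport equation.

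It follows that $f$ does not depend on $(t,x)$. Indeed, the spectral measure of the stationary field $f(\cdot,\cdot,v)$ is carried by the hyperplane $\{\omega+k\cdot v=0\}$. By separability, all these spectral measures are absolutely continuous with respect to one finite measure. For $(\omega,k)\ne0$, the set of $v$ satisfying $\omega+k\cdot v=0$ is null. By Fubini's theorem, for almost every $v$ the spectral measure is concentrated at the origin.

By Lemma B.1, almost surely either $f=0$ or $q\not\equiv0$. In the latter case, if $f\neq0$, (5.2) holds somewhere with $\lambda>0$. A nonnegative function with finite mass and energy that satisfies $f(v)f(v_*)=f(v')f(v'_*)$ almost everywhere is a Maxwellian [17]. Hence $f\in\mathfrak M$ almost surely.

The velocity distribution in the unit cube at time $0$ converges to $f$. By (3.1), its tails are uniformly small and its mass is bounded in $L^2$. Its expected distance to $\mathfrak M$ therefore tends to zero. The subsequence was arbitrary, so Theorem 2.1 follows. ∎

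## 6. Proof of the hydrodynamic limit: Theorem 2.2

We return to macroscopic variables. By (B) and conservation of energy, the energy per particle is bounded. Together with $e_N(0)\to0$, this gives $H(f_N^0|M^{\otimes N})\le CN$, so Section 5 applies.

**Evolution of the entropy.** With $c=v-u$, the equations (2.2) give
$$G:=(\partial_t+v\cdot\nabla_x)\log M_t=\frac1\Theta\Big(c\otimes c-\frac{|c|^2}d\mathrm{Id}\Big):\nabla u+\frac{c\cdot\nabla\Theta}{\Theta^2}\Big(\frac{|c|^2}2-\frac{d+2}2\Theta\Big).$$
For fixed $x$, $\log M_t(x,\cdot)$ is a collision invariant. A collision therefore changes $\sum_i\log M_t(z_i)$ by $O(\varepsilon(1+|v|^2+|v_*|^2))$. By the proof of Lemma 3.1(i) and (B), these changes add up to $O(N\alpha\varepsilon)=O(N\eta)$ in expectation.

Since $\int f_N\log f_N$ is conserved,
$$e_N(t_1)=e_N(0)-\int_0^{t_1}\!\!\int f_N^{(1)}G\,dz\,dt+O(\eta).$$
By (B), $\int f_N^{(1)}|G|\,dz$ is bounded in $L^2(0,T)$. Along a subsequence, $e_N$ therefore converges uniformly to a continuous function $e$.

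Take the local limit jointly with the macroscopic position $(t,x)$ of the origin. This point is uniform in $[0,T]\times\mathbf T^d$, and $f=M_{\rho',u',\Theta'}$ is a random Maxwellian. The Gaussian bound allows us to pass to the limit:
$$e(t_1)=-T\,\mathbb E\Big[\mathbf 1_{t\le t_1}\int f\,G(t,x,\cdot)\,dv\Big].\tag{6.1}$$

**A lower bound for the entropy.** Let $\mathcal H=\int\big(f\log(f/M_t)-f+M_t\big)\,dv$, evaluated at $(t,x)$. We claim that
$$T\,\mathbb E[\mathbf 1_{t\le t_1}\mathcal H]\le\int_0^{t_1}e(t)\,dt .\tag{6.2}$$
Partition the torus into $\alpha^d$ cubes. Let $\varphi(x,v)$ be equal, on each cube, to an element of a finite family $\mathcal F\subset C_c(\mathbf R^d)$. Under $M_t^{\otimes N}$,
$$\mathbb E\exp\sum_i\varphi(z_i)\le\exp\Big(N\int(e^\varphi-1)M_t\Big).$$
Sum over the $|\mathcal F|^{\alpha^d}$ choices of $\varphi$, apply the entropy inequality, and average over translations of the partition. This gives
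$$\int_{\mathbf T^d}\mathbb E\max_{\varphi\in\mathcal F}\Big(\langle\pi_{t,x},\varphi\rangle-\int(e^\varphi-1)M_t\,dv\Big)dx\le e_N(t)+\frac{\log|\mathcal F|}\mu+o(1).$$
Integrate in time, pass to the limit, and let $\mathcal F$ increase to a dense set. The variational formula for $\mathcal H$ yields (6.2).

**Conclusion.** Put $U=u'-u$ and $y=\Theta'/\Theta-1$. Gaussian integration gives
$$\Big|\int fG\,dv\Big|\le C\rho'\big(|U|^2+|U|^3+|U||y|\big),\qquad\mathcal H\ge\rho'\Big(\frac{|U|^2}{2\Theta}+\frac d2\big(y-\log(1+y)\big)\Big).$$
Let $R\geq1+2\sup|u|$. If $|U|\le R$, then $|\int fG\,dv|\le CR\,\mathcal H$.

If $|U|>R$, then $|u'|\ge R/2$. The half-space $\{(v-u')\cdot u'\ge0\}$ carries at least half of $\int(1+|v|^3)f\,dv$, and it lies in $\{|v|\ge R/2\}$. By the Gaussian bound on $\mathbb Ef$, this case contributes at most $Ce^{-bR^2/8}$ to (6.1).

Combining this with (6.2),
$$e(t_1)\le CR\int_0^{t_1}e(t)\,dt+Ce^{-bR^2/8}.$$
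Gronwall's lemma gives $e\le C\exp(CRT-bR^2/8)$, and letting $R\to\infty$ shows that $e=0$. The statement on the marginals follows from superadditivity of relative entropy with respect to a product measure and Pinsker's inequality. ∎

## Appendix A. Convexity estimates

**Lemma A.1.** *Along almost every trajectory, (4.2) has a unique solution, and*
$$\sum_{i,n}\big(|\delta x_{i,n}|^2+\kappa_{i,n}^2|\delta v_{i,n}|^2\big)\le C_Kh^{-4}\|\hat w\|^2 .$$
*In particular $\partial X_K/\partial X_0$ is invertible.*

*Proof.* View the system as a billiard in $\mathbf R^{dN}$ outside convex cylinders. Let $(\delta x(t),\delta v(t))$ solve the linearized equations, with jumps $w_n$ at the times $t_n$. Between jumps and collisions, $\frac d{dt}\,\delta x\cdot\delta v=|\delta v|^2$.

At a collision with unit normal $\mathsf n$, the vector $\delta x$ is reflected, so $|\delta x|$ is unchanged. Differentiating the reflection law shows that $\delta x\cdot\delta v$ increases by $2|\mathsf n\cdot v|\,\delta\mathsf n\cdot\delta y$, where $\delta y$ is the displacement of the contact point. This quantity is nonnegative by convexity.

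At $t_n$, the product $\delta x\cdot\delta v$ jumps by $w_n^x\cdot\delta v(t_n^-)+w_n^v\cdot\delta x(t_n^+)$. It vanishes at both ends of the interval. With $\mathcal E=\int_0^K|\delta v|^2\,dt$, we get
$$\mathcal E\le\sum_n\big(|w_n^x\cdot\delta v(t_n^-)|+|w_n^v|\,|\delta x(t_n^+)|\big).$$

The variation $\delta v_i$ is constant on $(t_n-\kappa_{i,n}^2h^2,t_n)$. Hence $\sum_{i,n}\kappa_{i,n}^2|\delta v_i(t_n^-)|^2\le\mathcal E/h^2$. Integrating backward from $\delta x_{n_K}=0$ gives $\sup|\delta x|\le\sqrt{K\mathcal E}+\sqrt{K/h}\,\|\hat w\|$.

It follows that $\mathcal E\le C_Kh^{-1}(\|\hat w\|\sqrt{\mathcal E}+\|\hat w\|^2)$, so that $\mathcal E\le C_Kh^{-2}\|\hat w\|^2$. This proves the estimate. The linear system is square, so the estimate also gives existence and uniqueness. ∎

**Lemma A.2.** *Two lifted trajectories on $[0,K]$ with the same itinerary, the same initial velocities and the same final positions coincide.*

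*Proof.* Pair the corresponding straight segments of the two trajectories. Denote their velocities by $v,\bar v$ and their durations by $\ell,\bar\ell$. Then
$$(v-\bar v)\cdot(\ell v-\bar\ell\bar v)-\tfrac12(\ell-\bar\ell)(|v|^2-|\bar v|^2)=\tfrac12(\ell+\bar\ell)|v-\bar v|^2 .$$
Sum over all segments and regroup the left-hand side by endpoints. The terms at times $0$ and $K$ vanish. At each collision, the terms involving collision times cancel by conservation of energy.

Let $\lambda\nu$ and $\bar\lambda\bar\nu$, with $\lambda,\bar\lambda>0$, be the momenta transferred in this collision in the two trajectories. The remaining term is
$$-\eta(\lambda\nu-\bar\lambda\bar\nu)\cdot(\nu-\bar\nu)=-\eta(\lambda+\bar\lambda)(1-\nu\cdot\bar\nu)\le0 .$$
So all corresponding velocities agree. The final states coincide, and therefore so do the trajectories. ∎

## Appendix B. Absence of collisionless limits

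We use kinetic variables, and the fact, proved in Section 5.3, that $f$ does not depend on $(t,x)$.

**Lemma B.1.** $\mathbb P(q\equiv0,\ f\ne0)=0$.

*Proof.* Suppose otherwise. There are then $R,\rho_0>0$ such that the event
$$\Omega_0=\Big\{q\equiv0,\ \ \rho_R:=\int_{|v|\le R}f\,dv\ge\rho_0\Big\}$$
has probability $p_0>0$.

Colour the particles red or blue by independent fair coins. Let $\mathcal S$ be the set of red particles of speed at most $R$ that have no collision during $[0,K]$. On $\Omega_0$, the rescaled empirical measure of $\mathcal S$ converges in probability to $\frac12f\mathbf 1_{|v|\le R}$.

Let $\beta\geq0$ be continuous, supported in the unit ball, with integral one. Put
$$U(x,v)=\frac1\eta\sum_{r\in\mathcal S}\int_0^K\beta\Big(\frac{x+sv-x_r-sv_r}\eta\Big)ds .$$
A blue particle that has no collision during $[0,K]$ satisfies $U=0$.

Let $\varpi$ be the uniform probability on $[0,1]^d\times\{|v|\le R\}$. On $\Omega_0$, $\int U\,d\varpi\to K\rho_R/2$. Write $\int U^2d\varpi$ as an integral over two times $s,s'$.

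- When $|s-s'|\ge1$, the pair $(x+sv,x+s'v)$ has a bounded, almost everywhere continuous density under $\varpi$. On $\Omega_0$, this part therefore converges to a limit at most $(K\rho_R/2)^2$.
- The part $|s-s'|\le1$ has expectation at most $CK$. For two distinct particles this follows from (3.1). For a repeated particle we also use that $|v-v_r|^{-1}$ is locally integrable when $d\ge2$.

Call a unit cube *good* if the translate of $\varpi$ to that cube gives mass at most $K^{-1/3}$ to $\{U=0\}$. By the inequalities of Markov and Chebyshev, for $K$ large and then $N$ large, $\Omega_0$ occurs and the cube at the origin is good with probability at least $p_0/2$.

Let $\mathcal A(\mathcal S)$ be the set of $(x,v)$ such that $x$ lies in a good cube, $|v|\le R$ and $U(x,v)=0$. On $\Omega_0$, almost all blue particles near the origin have no collision during $[0,K]$. By translation invariance, the expected number of blue particles in $\mathcal A(\mathcal S)$ is therefore at least $(p_0\rho_0/4-o(1))N$.

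Now work under the product measure. Fix the colouring and the red particles, and replace $\mathcal S$ by any subset $\mathcal S'$ of the red particles. The blue particles then lie in $\mathcal A(\mathcal S')$ independently, each with probability at most $C_RK^{-1/3}$. Hence
$$\mathbb E_{M^{\otimes N}}\exp\Big(\tfrac13\log K\cdot\max_{\mathcal S'}\#\{\text{blue particles in }\mathcal A(\mathcal S')\}\Big)\le2^N(1+C_R)^N .$$
By the entropy inequality, the expected number of blue particles in $\mathcal A(\mathcal S)$ is at most $CN/\log K$, with $C$ independent of $K$. This is a contradiction for $K$ large. ∎
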